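\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\dv}{\operatorname{div}}

\title{Non-proper helicoid-like limits of closed minimal surfaces for an open set of metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on every closed $3$-manifold admitting positive scalar curvature, and for every genus, there is a nonempty open set of such metrics each of which has a sequence of closed embedded minimal surfaces of that genus converging to a non-proper minimal lamination with two helicoid-like singularities on a strictly stable $2$-sphere. In particular, no genericity assumption makes the genus bound the area or the Morse index in positive scalar curvature. The construction starts from an example of M. Calle and D. Lee.
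\end{abstract}

\maketitle

\section{Introduction}

Closed embedded minimal surfaces of fixed genus in a $3$-manifold of positive scalar curvature may have unbounded area. For bumpy metrics, the limit of such a sequence is expected to be a singular lamination whose noncompact leaves accumulate on strictly stable $2$-spheres, either through catenoidal necks or through a pair of double spiral staircases; see \cite{cdm}. Colding and De Lellis \cite{cd} constructed limits of the first kind. Calle and Lee \cite{calle-lee} obtained the second kind for a warped product metric on $\S^2\times\S^1$, as a limit of cylinders with boundary on an unstable sphere. Both constructions use rotational symmetry. We show that the second kind occurs as a limit of \emph{closed} surfaces, of any genus and in any manifold, and that it survives \emph{all} small perturbations of the metric.

In positive Ricci curvature, the embedded minimal surfaces of a given genus form a compact set, by Choi and Schoen \cite{choi-schoen}. In positive scalar curvature, an index bound gives finiteness for generic metrics \cite{carlotto}, \cite{ckm}. Pitts and Rubinstein asked whether the genus bounds the index, and this fails for particular metrics \cite{hnr}, \cite{cd}. Without a curvature assumption, there are open sets of metrics with stable surfaces of fixed genus and unbounded area \cite{cm-tori}, \cite{dean}, \cite{kramer}. The closest result on persistence is due to Qiu and Yin \cite{qiu-yin}. They find an open set of metrics of positive scalar curvature on $\mathbf{RP}^3$ whose lifts contain minimal spheres of unbounded index. Those spheres are built from catenoidal necks and descend to projective planes, and the lifted metrics, being antipodally invariant, are nowhere dense among the metrics on $\S^3$. For non-proper limits of minimal disks with boundary, see \cite{cm-proper} and \cite{hw-limits}.

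We prove the following theorem:

\begin{theorem}\label{main}
Let $M$ be a closed connected $3$-manifold and let $\gamma\ge0$ be an integer. There is a nonempty $C^\infty$-open set $\mathcal U$ of metrics on $M$, all of positive scalar curvature if $M$ admits such a metric, with the following property. Each $g\in\mathcal U$ has a strictly stable minimal $2$-sphere $\Gamma$, distinct points $p_1,p_2\in\Gamma$, and a sequence of closed, connected, orientable, embedded minimal surfaces $\Sigma_n$ of genus $\gamma$ such that:
\begin{enumerate}
\item In $M\backslash\{p_1,p_2\}$, the $\Sigma_n$ converge with locally bounded curvature to a minimal lamination with leaves $\Gamma\backslash\{p_1,p_2\}$, $\Sigma^+$ and $\Sigma^-$. The last two lie on opposite sides of $\Gamma$, and $\overline{\Sigma^\pm}\backslash\Sigma^\pm=\Gamma$.
\item Outside a compact subset, $\Sigma^\pm$ consists of two infinite-valued graphs that spiral into $\Gamma$, joined along two curves that end at $p_1$ and $p_2$.
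\item Blow-ups of $\Sigma_n$, and of $\Sigma^\pm$, at suitable points tending to $p_i$ converge as pointed surfaces to a helicoid.
\item The area and the Morse index of $\Sigma_n$ tend to infinity.
\end{enumerate}
\end{theorem}

A nonempty open set meets every dense set, for instance the set of bumpy metrics \cite{white-bumpy}. This gives:

\begin{corollary}
Suppose that $M$ admits positive scalar curvature, and fix $\gamma$. Every dense subset of the space of metrics of positive scalar curvature on $M$ contains a metric with infinitely many closed embedded minimal surfaces of genus $\gamma$, of unbounded area and index. In particular, this holds for minimal $2$-spheres in $\S^3$.
\end{corollary}

We make no claim about the other half of the expected picture, that no further kinds of limits occur.

In section \ref{s-spirals} we describe double spiral staircases with moving axes by a few inequalities, and show that these inequalities improve themselves. In section \ref{s-model} we build a model lamination that is invariant under a half-turn. It comes from graphs in the angular variable, as in \cite{calle-lee} and in the work of Hoffman and White \cite{hw-limits}. Sections \ref{s-admissible} and \ref{s-unique} show that the model is isolated. The main point there is that the position of the axes is measured by fluxes that are almost conserved. In section \ref{s-sequence}, a degree argument then gives closed surfaces for all metrics in a neighborhood that does not depend on the number of turns. We take their limit in section \ref{s-limit}.

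\section{Preliminaries}\label{s-prelim}

We write points of $\S^2$ as $(\sin\phi\cos\theta,\sin\phi\sin\theta,\cos\phi)$, and we let $\phi$ run over the whole circle $\S^1=\R/2\pi\mathbf Z$. On the hemispheres about the poles $o_1=\{\phi=0\}$ and $o_2=\{\phi=\pi\}$ we put $r=\phi$ and $r=\pi-\phi$, respectively, so that $|r|\le\pi/2$. Normal coordinates about the pole are then $re_\theta$, where $e_\theta=(\cos\theta,\sin\theta)$. On $\S^2\times\R$, let $\bar g=g_{\S^2}+dz^2$, let $R$ be the rotation by $\pi$ about the poles, and let
$$g_f=e^{2f(z)}\bar g,\qquad \Gamma=\{z=0\},\qquad\Omega=\{|z|\le1\}.$$
A graph $z=W$ is minimal for $g_f$ when
\begin{equation}\label{mse}
\dv\frac{\nabla W}{\sqrt{1+|\nabla W|^2}}=\frac{2f'(W)}{\sqrt{1+|\nabla W|^2}}.
\end{equation}

Fix a smooth even function $f_1$, nondecreasing on $[0,\infty)$ and constant on $[2,\infty)$, with $f_1(0)=0$ and $f_1''>0$ on $[-1,1]$. We will take $f=t_0f_1$ with $t_0>0$ small. Then $g_f$ has positive scalar curvature, and the Jacobi operator of $\Gamma$ is $\Delta-2f''(0)$. In $\Omega$, the difference of two solutions of \eqref{mse} has no positive local maximum, because $f'$ is strictly increasing.

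We call a metric defined near $\Omega$ \emph{adapted} if $\Gamma$ is minimal and strictly stable, and every other slice $\{z=a\}\subset\Omega$ has nonzero mean curvature vector pointing towards $\Gamma$. For such a metric, $|z|$ has no positive interior local maximum on a minimal surface in $\Omega$. Every metric close to $g_f$ for which $\Gamma$ is minimal is adapted.

We will often use that two minimal surfaces through a point either coincide near it or cross transversally along arcs arbitrarily close to it. We also need three known theorems. The first combines results of Colding and Minicozzi \cite{cm-cy} and of Meeks and Rosenberg \cite{mr}:

\begin{theorem}\label{helicoid}
A complete, simply connected, nonflat, injectively immersed minimal surface in $\R^3$ is a helicoid.
\end{theorem}

White \cite[Theorem 2.1]{white-space} proved that the pairs consisting of a $C^k$ metric and a closed embedded minimal surface form a Banach manifold. The projection to the metrics is Fredholm of index zero, and its critical points are the surfaces with a nonzero Jacobi field. Fredholm maps are locally proper, so a compact, relatively open part of a fiber has a mod $2$ degree \cite{smale}. The invariance of this degree gives:

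\begin{theorem}\label{degree}
Let $g_t$, $0\le t\le1$, be a continuous path of smooth metrics on $M$. In the space of pairs $(t,\Sigma)$ with $\Sigma$ closed, embedded and $g_t$-minimal, with the topology of smooth one-sheeted convergence, let $\mathcal K$ be compact and open. If $\mathcal K$ has exactly one surface over $t=0$, and that surface has no nonzero Jacobi field, then $\mathcal K$ has a surface over $t=1$.
\end{theorem}

The third is the construction of Gromov and Lawson \cite{gl}, in its equivariant form \cite{bb}:

\begin{theorem}\label{surgery}
A metric of positive scalar curvature on a $3$-manifold can be changed in an arbitrarily small punctured ball about a point $x$, keeping the scalar curvature positive, so that the puncture becomes a round cylindrical end. If a finite group acts isometrically near $x$ and fixes $x$, the new metric can be taken invariant, with the group acting on the cross-sections as it does on the unit tangent sphere at $x$.
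\end{theorem}

We will also use two conformal changes $e^{2\varphi}g$. Let $t$ be the signed distance from a two-sided embedded surface, and let $\zeta(t)$ be an even cutoff function equal to $1$ near $0$.
\begin{itemize}
\item[(C1)] If the mean curvature $H=\dv\nu$ has compact support, then $\varphi=-\frac12\zeta tH$ makes the surface minimal.
\item[(C2)] If the surface is minimal and $b$ has compact support, then $\varphi=-\frac14\zeta t^2b$ keeps it minimal, keeps its induced metric, and changes its Jacobi operator $L=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$ to $L+b$.
\end{itemize}
Both changes preserve the symmetries of the data.

\begin{lemma}\label{liouville}
Every bounded Jacobi field on the standard helicoid $(re_\theta,\theta)\subset\R^3$ is the normal component of a constant vector.
\end{lemma}

\begin{proof}
With $r=\sinh s$, the equation is $v_{ss}+v_{\theta\theta}+2v/\cosh^2s=0$. It implies that $v_s+v\tanh s$ is a bounded harmonic function on $\R^2$, hence a constant $a$. So $v=a\tanh s+\alpha(\theta)/\cosh s$, and the equation gives $\alpha''+\alpha=0$.
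\end{proof}

\section{Double spirals}\label{s-spirals}

Fix an even cutoff function $\chi(r)$, equal to $1$ for $|r|\le\frac12$ and to $0$ for $|r|\ge1$, and a small absolute constant $\eta>0$. Let $I$ be an interval. We consider smooth maps $X=(P,w):\S^1\times I\to\S^2\times\R$ such that, on the hemisphere about $o_i$,
\begin{equation}\label{form}
P(\phi,\theta)=re_\theta+\chi(r)c_i(\theta),\qquad c_i'(\theta)\in\R e_\theta .
\end{equation}
The two curves $r=0$ are the \emph{axes}, and they cut the surface into two \emph{halves}. Let $z_i(\theta)$ be the value of $w$ on the $i$-th axis, and call $h_i=z_i'$ the \emph{pitch}. We say that $X$ is a \emph{double spiral} if it has no transversal self-intersections, $h_i>0$, and
\begin{equation}\label{defect}
d(\theta):=\max_\phi\big(|w_\phi|+|w_{\phi\theta}|\big)+\sum_{i=1}^2\Big(|c_i|+h_i+\frac{|c_i'|+|h_i'|}{h_i}\Big)\le\eta .
\end{equation}
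On a given hemisphere we drop the index $i$ and put $\rho=|r|+h$. The \emph{tilt} $\tau$ is the length of the horizontal part of the $\bar g$-unit normal $\bar\nu$. By \eqref{defect}, $\log h_i$ is $\eta$-Lipschitz, and
\begin{equation}\label{lip}
|w_\theta-h|\le d|r|,\qquad |c_i(\theta)-c_i(\theta')|\le\eta|z_i(\theta)-z_i(\theta')|.
\end{equation}
For $|r|\le\frac12$, writing $c'=\kappa e_\theta$ and using the Euclidean frame $(e_\theta,e_\theta',\partial_z)$, we have
\begin{equation}\label{normal}
X_r\times X_\theta=(-rw_r,\ \kappa w_r-w_\theta,\ r)=(0,-h,r)+O(d\rho).
\end{equation}

Suppose that $X$ is minimal for a metric that is uniformly equivalent to $\bar g$ and has bounded derivatives. The following two facts hold, with uniform constants, when $\theta$ is at distance at least $1$ from $\partial I$.

\smallskip
(P1) \emph{The geometry is bounded on the scale $\rho$.} By \eqref{defect} and \eqref{normal}, the induced metric is uniformly equivalent to $d\phi^2+\rho^2d\theta^2$, and the tangent plane varies little on intrinsic balls of radius a small multiple of $\rho$. Interior estimates for minimal graphs give $|\nabla^lA|\le C_l\rho^{-1-l}$. Near a point with $|r|\ge h/2$, the surface is a graph $z=W$ with bounded gradient over a disk of radius comparable to $\rho$.

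\smallskip
(P2) \emph{The surface determines its parametrization.} The axes are the curves where the tangent plane is vertical, and $e_\theta$ is the horizontal direction in that plane. This determines $c_i$ and $P$. The curve $X(\cdot,\theta)$ starts as the almost horizontal branch of the intersection of the surface with that plane, and continues as a lift of $P(\cdot,\theta)$. These conditions are uniformly nondegenerate on the scale $\rho$. Indeed, at $r=0$ the vertical component of the normal has $r$-derivative comparable to $1/h$, and the Euclidean second fundamental form has $A(X_r,X_r)=0$ and $|A(X_r,X_\theta)|=1$. By the implicit function theorem and the Morse lemma with parameters, every smoothly nearby surface has a unique nearby parametrization of the form \eqref{form}. It depends smoothly on the surface, with scale-invariant bounds, and near the axes it commutes with coordinate translations. In particular, (P1) gives scale-invariant bounds on all derivatives of $X$.

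\smallskip
For $|r|\ge h$, let the \emph{separation} $\sigma(\phi,\theta)$ be the height over $P(\phi,\theta)$ of the local graph through $X(\phi,\theta+2\pi)$, minus $w(\phi,\theta)$. At $|r|=h$ we have $\sigma=2\pi h(1+O(\eta))$. Since sheets do not cross, $\sigma>0$ everywhere. Part (c) below is a form of the sublinear growth of the separation used by Colding and Minicozzi \cite{cm-multi}.

\begin{lemma}\label{blowup}
Let $X_j$ be double spirals over $I_j$, minimal for metrics with uniform bounds as above. Suppose that $\operatorname{dist}(\theta_j,\partial I_j)\to\infty$ and that $h=h_i(\theta_j)\to0$ for one index $i$. Rescale about the point of the $i$-th axis with parameter $\theta_j$.
\begin{enumerate}
\item[(a)] The rescalings by $1/h$ subconverge to an injectively parametrized helicoid.
\item[(b)] If $r_j\to0$ and $r_j/h\to\infty$, the rescalings of either half by $1/r_j$ subconverge to the universal cover of a punctured plane.
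\item[(c)] At $\theta=\theta_j$ and for $h\le|r|\le\pi/2$, we have $\rho|\nabla\sigma|\le C\sigma$ and
$$C^{-1}(\rho/h)^{-1/50}\le\sigma/h\le C(\rho/h)^{1/50}.$$
\item[(d)] Suppose also that the metrics converge to one conformal to $\bar g$, that $h_i(\theta_j)$ and $c_i(\theta_j)$ tend to $0$ for both $i$, and that $\tau\to0$ along all sequences of points with $\theta-\theta_j$ bounded and $\rho/h\to\infty$. Then the limit in (a) is a translate of the standard helicoid, and $d(\theta_j)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Smooth subsequential limits exist by (P1) and (P2). They are minimal for a flat metric and have no transversal self-intersections.

(b) The limit has the form $(re_\theta,w)$, with $r>0$ (say), $\theta\in\R$, $|w_r|\le\eta$ and $|w_\theta|\le\eta r$. Its metric is uniformly equivalent to $r^2((d\log r)^2+d\theta^2)$, so it is parabolic. Its Gauss map omits an open set and is therefore constant.

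(a) The limit is a nonflat immersion $X=(re_\theta+c(\theta),w)$ of $\R^2$. With $r=h(\theta)\sinh s$, its metric is uniformly equivalent to $\rho^2(ds^2+d\theta^2)$, so it is parabolic.

Suppose that $\int_0^\infty h\,d\theta<\infty$. Then $h\to0$ and the axis converges to a point. As $l\to\infty$, the maps $X(r,\theta+2\pi l)$, $r>0$, subconverge to a surface of the kind considered in (b), that is, to a punctured plane. The surface $X$ cannot cross this punctured plane transversally, since it would then cross itself. So it misses the plane, and the distance to the plane is a nonconstant positive harmonic function. This contradicts parabolicity. The same applies to $\theta\to-\infty$, and it follows that $X$ is complete.

If two points have the same image, the sheets through them coincide. The resulting local isometry extends to an isometry $G$ of the complete, simply connected, analytic surface, with $X\circ G=X$. It preserves the set where the tangent plane is vertical, which is the axis. Since $X$ is injective on the axis, $G$ fixes it pointwise, and since $X$ is an immersion, $G$ is the identity. Now apply Theorem~\ref{helicoid}.

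(c) As a difference of two minimal graphs, $\sigma$ solves a linear elliptic equation with coefficients bounded on the scale $\rho$. The Harnack inequality gives $\rho|\nabla\log\sigma|\le C$. In the situation of (b), suitable multiples of $\sigma$ converge to a positive harmonic function on the universal cover of the punctured plane, which is constant. Hence there is $T$ such that $\rho|\partial_r\log\sigma|\le1/50$ for $Th\le|r|\le1/T$ and large $j$. Integrate from $|r|=h$.

(d) In the limit helicoid, $|A|\to0$ and $\tau\to0$ as $r\to\infty$, so its axis is vertical. By (P2), its parametrization is the standard one. Thus $|c'|/h$ and $|h'|/h$ tend to $0$, and so do $w_\phi$ and $w_{\phi\theta}$ at points where $\rho/h$ is bounded. At points where $\rho/h\to\infty$, we have $\nabla W\to0$ on the whole local graph, so $\rho|\nabla^2W|\to0$ by (P1) and interpolation. Since $|P_\theta|\le C\rho$, this again gives $w_\phi,w_{\phi\theta}\to0$.
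\end{proof}

\begin{lemma}\label{ends}
Let $X$ be a double spiral in $\Omega$ over a half-line, minimal for an adapted metric. As $|\theta|\to\infty$, the $h_i$ tend to $0$, the $c_i$ converge, and $w\to0$ uniformly.
\end{lemma}

\begin{proof}
The $z_i$ are monotone and bounded, which gives the first two claims by \eqref{defect}. The translates $X(\phi,\theta+2\pi l)$ subconverge uniformly, and smoothly off the axes. By Lemma~\ref{blowup}(c), the limit of each half is a single-valued Lipschitz minimal graph over a twice punctured sphere. The punctures are removable, so the graph is $\Gamma$ by the maximum principle.
\end{proof}

\section{The model lamination}\label{s-model}

We call a double spiral \emph{straight} if $c_i=0$, $w$ is even in $\phi$, and $w_\theta>0$. Such a surface is embedded and $R$-invariant, and it can be written as $\theta=u(\phi,z)$. It is minimal for $g_f$ when
\begin{equation}\label{theta}
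\dv\big(e^{2f}Q^{-1}\sin^2\phi\,\nabla u\big)=0,\qquad Q=\sqrt{1+\sin^2\phi\,|\nabla u|^2},
\end{equation}
in the flat $(\phi,z)$-plane. If we regard $u$ as a rotationally symmetric function on $\S^3\times\R$, this becomes the nonsingular elliptic equation $\dv(e^{2f}Q^{-1}\nabla u)=0$. The next proposition is a version of the Calle--Lee example, with the estimates that we need.

\begin{proposition}\label{model}
Let $f=t_0f_1$ with $t_0>0$ small. There are straight $g_f$-minimal double spirals $S^\pm\subset\{\pm z>0\}$ over $\R$, with $d\le\eta/2$, such that:
\begin{enumerate}
\item On $S^\pm$, $w\to0$ as $\theta\to\mp\infty$ and $w\to\pm\infty$ as $\theta\to\pm\infty$.
\item Along a sequence of heights tending to $\pm\infty$, the vertical translates of $S^\pm$ converge smoothly to a surface $\theta=az+a'$.
\item There is a sequence of straight double spirals $S_m$ with $d\le\eta/2$, $g_f$-minimal in $\{|z|\le2\}$, that converges smoothly on compact sets to $S^+$, and to $S^-$, after suitable shifts of $\theta$ by multiples of $2\pi$.
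\end{enumerate}
\end{proposition}

\begin{proof}
For the moment let $f$ be the $2m$-periodic extension of $tf_1|_{[-m,m]}$. We look for solutions of \eqref{theta} with $u_z>0$ and with $u-mz$ periodic of period $2m$ in $z$. For $0<\phi<\pi$, the vertical component of the unit normal is $\nu_3=Q^{-1}u_z\sin\phi$. By \eqref{theta}, the flux $F=e^{2f}\int_0^\pi\nu_3\sin\phi\,d\phi$ does not depend on $z$. Taking $z=0$ gives $F\le2$. Multiplying \eqref{theta} by $u$ and integrating over a period gives
$$2m^2F=\iint e^{2f}\,\frac{Q^2-1}{Q}\ge\iint(u_z\sin\phi-1)=4m^2-2\pi m .$$
Therefore
\begin{equation}\label{deficit}
\int_0^\pi(1-\nu_3)\sin\phi\,d\phi=2-Fe^{-2f(z)},\qquad 2-\frac\pi m\le F\le2 .
\end{equation}
If $d\le\eta$, then $\nu_3$ has a uniform modulus of continuity in $(\phi,z)$ away from the axes, because the rotated copies of a half are disjoint and have bounded curvature there.

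We claim that if $t\le t_0$ is small and $m$ is large, then $d\le\eta$ implies $d\le\eta/2$. Consider a sequence with $t\to0$ and $m\to\infty$. By \eqref{deficit}, $\tau\to0$ uniformly away from the axes, so $h_i\to0$ uniformly by \eqref{lip}. The planes in Lemma~\ref{blowup}(b) have $w_\theta\ge0$, so they are horizontal. Thus Lemma~\ref{blowup}(d) applies at any $\theta_j$, which proves the claim.

Now fix $m$ large, and consider the set of $t\in[0,t_0]$ for which there is a solution with $u_z>0$ and $d\le\eta$. It contains $0$, where $u=mz$. It is open by the claim and the implicit function theorem, since the linearized operator is elliptic and in divergence form on a closed manifold, hence invertible modulo constants. It is also closed. Indeed, $h_i$ is periodic with mean $1/m$ and $\log h_i$ is Lipschitz, so $\rho$ is bounded below and (P1) gives smooth limits. These satisfy $w_\theta>0$ by the strong maximum principle, as $w_\theta$ solves the linearization of \eqref{mse}. Let $S_m$ be a solution for $t=t_0$.

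Next, for each $\delta>0$, we show that $w_\theta(\cdot,\theta)$ has a positive lower bound, independent of large $m$, wherever $\delta\le|w(\pi/2,\theta)|\le m/2$. Otherwise we translate and pass to a limit of one half. In this limit $w_\theta$ vanishes at a point off the axes; if a pitch tends to $0$, this follows from Lemma~\ref{blowup}(c). So $w_\theta\equiv0$, and the limit is a Lipschitz, hence smooth, minimal graph over $\S^2$. The limit metric is $g_{t_0f_1}$ or a product, so the graph is a slice by the maximum principle. Then $\nu_3\to1$ along a slice with $|z|\ge\delta$, contradicting \eqref{deficit}.

Shift $\theta$ so that $w(\pi/2,\theta)=1$ for some $\theta\in[0,2\pi]$. The pitches are bounded below there, so a subsequence converges to a straight double spiral $S^+$. By \eqref{deficit}, the tilt of $S_m$ along $\{z=0\}$ tends to $0$ off the axes. Since $w_\theta>0$ on $S^+$, it follows that $w>0$ on $S^+$. By the lower bound for $w_\theta$, the range of $w(\pi/2,\cdot)$ is $(0,\infty)$. With Lemma~\ref{ends}, this gives (1). We construct $S^-$ in the same way from a further subsequence, which gives (3).

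For $|z|\ge3$, all derivatives of $u$ on $S^\pm$ are bounded. So translates subconverge to an entire solution with constant $f$. Its derivative $u_z$ is a bounded solution of a uniformly elliptic equation in divergence form on $\S^3\times\R$. By the Caccioppoli inequality it is constant. Then \eqref{theta} forces $u_\phi=0$, which proves (2).
\end{proof}

We now close up the outer ends of $S^\pm$; compare the connected sums in \cite{cd}.

\emph{Untwisting.} At a large height given by (2), interpolate from $u$ to $az+a'$. Then continue with a function of $z$ alone whose derivative goes very slowly to $0$. The mean curvature of the new surface has compact support and is as small as we like in $C^2$, while its geometry and the width of a tubular neighborhood stay uniformly controlled. So (C1) makes it minimal and keeps the scalar curvature positive. Each surface now ends as the product of a great circle through the poles with a half-line, in a round cylinder.

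\emph{Caps.} By Lawson \cite{lawson}, the round $\S^3$ contains an embedded minimal surface of genus $\gamma$ that contains a great circle and is invariant under the half-turn about it. In Fermi coordinates about this surface the metric is $dt^2+e^{2a}G_t$, where the metrics $G_t$ all have the same area form and $a=O(t^2)$. Its scalar curvature is
$$\mathrm{Scal}(e^{2a}G_t)-4a_{tt}-6a_t^2-\tfrac14|\partial_tG_t|_{G_t}^2 .$$
Replace $G_t$ by $G_{\lambda(t)}$, where $\lambda$ is odd, vanishes near $0$, equals $t$ for $|t|\ge\delta$, and has $0\le\lambda'\le1+\delta$. This lowers the scalar curvature by at most $O(\delta)$. Then cut off, near $t=0$, the part of $a$ that is odd in $t$. That part is $O(t^3)$, so this change is small in $C^2$. (Deformations of this kind are studied in \cite{bh}.) The half-turn is still an isometry, and now $t\mapsto-t$ is an isometry near the surface. Apply Theorem~\ref{surgery}, with the group generated by these two maps, at a point of the great circle. The surface stays minimal, since near that point it is the fixed set of a reflection.

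After scaling, we attach this cap to the top of our cylinder, and a cap of genus $0$ to the bottom. We obtain an $R$-invariant metric of positive scalar curvature on $\S^3$, equal to $g_f$ on $\{|z|\le2\}$. It has an embedded $R$-invariant minimal surface $\Sigma_\infty$ with two components, of genus $\gamma$ and $0$, each with one end spiraling into $\Gamma$.

Finally, take the connected sum with $M$ in a small ball away from $\Sigma_\infty\cup\{|z|\le2\}$, using Theorem~\ref{surgery} if $M$ admits positive scalar curvature. Call the resulting metric on $M$ $g_0$. The half-turn $R$ is still defined on a fixed neighborhood $M_0$ of $\Sigma_\infty\cup\{|z|\le2\}$. We call a metric on $M$ \emph{symmetric} if it is $R$-invariant on $M_0$ and equals $g_f$ on $\Omega$.

\section{Admissible surfaces}\label{s-admissible}

After shifting $\theta$ by multiples of $2\pi$, the ends of $\Sigma_\infty$ are $S^-$ over $[0,\infty)$ and $S^+$ over $(-\infty,0]$, both contained in $\{|z|<\frac12\}$. We call $|\theta|$ the \emph{depth}. Let $K_k$ be the compact surface obtained from $\Sigma_\infty$ by removing the points of depth greater than $k$, and write $\|y\|_k=\|y\|_{C^{2k}(K_k)}$.

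For $k\ge5$, choose $0<\delta_k\le1/k$ so small that the $g_0$-normal graph of any $y$ with $\|y\|_k\le\delta_k$ is embedded in $M_0$, and that (P2) applies to it. We require its parametrizations at depth at most $k-1$ to be $1/k$-close in $C^k$ to those of $S^\pm$.

Let $g$ be adapted and let $n\ge k$ be an integer. A closed embedded $g$-minimal surface is \emph{$(k,n)$-admissible} if it contains such a graph, and is obtained by joining the two components of the graph over $K_0$ by an embedded double spiral $X$ in $\Omega$ over $[0,2\pi n]$. Here $X(\phi,\theta)$ for $0\le\theta\le k-1$, and $X(\phi,2\pi n+\theta)$ for $1-k\le\theta\le0$, must be the two parametrizations above. The depth is now the distance from $\theta$ to $\{0,2\pi n\}$. Such a surface is connected and orientable, of genus $\gamma$.

We define \emph{$(k,\infty)$-admissible} surfaces in the same way, with two double spirals in $\Omega$ over the two half-lines. We require each $c_i$ to have the same limit on both. Thus $\Sigma_\infty$ is $(k,\infty)$-admissible for $g_0$ and every $k$.

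\begin{lemma}\label{compact}
Let $g_j\to g$, all adapted. Let $\Sigma_j$ be $(k,n_j)$-admissible for $g_j$, with $k$ fixed, $n_j$ finite, and $n_j\to n\le\infty$. Then a subsequence converges, smoothly over $K_k$ and at bounded depth, to a $(k,n)$-admissible surface for $g$. If $n=\infty$, the limit is disjoint from $\Gamma$.
\end{lemma}

\begin{proof}
The pitches are bounded below at depth $0$, hence at bounded depth. So (P1), (P2) and interior estimates on $K_k$ give a smooth limit without transversal self-intersections. If $n=\infty$, then $w\to0$ at both ends by Lemma~\ref{ends}. Applying \eqref{lip} to $\Sigma_j$ shows that the limits of $c_i$ at the two ends agree. The limit surface misses $\Gamma$, since otherwise it would cross its own sheets that accumulate on $\Gamma$.

In both cases the limit is a proper immersion, into $M$ or into $M\backslash\Gamma$, whose sheets coincide wherever they meet. Its multiplicity is therefore locally constant. The multiplicity is $1$ outside $\Omega$, so the limit is embedded.
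\end{proof}

An \emph{approximating sequence} consists of adapted metrics $g_j\to g_0$ and $(k_j,n_j)$-admissible surfaces $\Sigma_j$ for $g_j$, with $k_j\to\infty$ and $n_j\le\infty$. The constant sequence $\Sigma_\infty$ is an example. A sequence of parameters $\theta_j$ is \emph{deep} if its depth tends to infinity.

\begin{lemma}\label{decay}
For an approximating sequence there is $C$ such that, for large $j$ and $i=1,2$,
\begin{equation}\label{tilt}
\tau\le C(h/\rho)^{3/4},\qquad |w|\le Ch_i^{3/4},\qquad h_1+h_2\le Ch_i^{15/16}.
\end{equation}
Along any deep sequence, $w\to0$, $d\to0$, and the blow-ups at the axes subconverge to the standard helicoid.
\end{lemma}

\begin{proof}
At bounded depth we have smooth convergence, so it suffices to bound the ratios in \eqref{tilt} along an arbitrary deep sequence $\theta_j$. By the maximum principle, $|w|$ beyond any depth is bounded by its maximum at that depth. Hence $w\to0$ along deep sequences. Then $h_i\to0$ and $c_i\to0$ by \eqref{defect} and \eqref{lip}. Applying Lemma~\ref{blowup}(c) for both axes at the equator gives $\bar h:=h_1+h_2\le Ch_i^{49/51}$, and so the third inequality.

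We work on one half, say $0\le\phi\le\pi$. Put
$$\beta=(h/\rho)^{4/5}+\bar h^{4/5}\rho^{-1/2},\qquad
\Lambda_j=\max_{|\theta-\theta_j|\le\pi}\frac\tau\beta+\frac{|w(\pi/2,\theta_j)|}{\bar h^{4/5}}.$$
Integrating along the surface gives $|w|\le C\Lambda_j\bar h^{4/5}$ for $|\theta-\theta_j|\le\pi$. Since $\bar h^{4/5}\le Ch_i^{3/4}$, it is enough to show that $\Lambda_j$ is bounded.

Suppose that $\Lambda_j\to\infty$. By Lemma~\ref{blowup}(c), passing from one sheet to the next changes $W$ and $\rho\nabla W$ by $O(\rho\beta)$. So our bounds extend to any fixed number of turns, and the limits below are single-valued. Since $\Gamma$ is minimal, $W$ solves a homogeneous linear elliptic equation with bounded coefficients.

Assume first that $\tau/\beta\ge\Lambda_j/2$ at points $x_j$ with $\rho_j=\rho(x_j)\to0$. As $\tau\le1$, we have $\rho_j/h\to\infty$. Rescale the base by $1/\rho_j$ about the axis, and consider
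$$\frac{W-W(x_j)}{\Lambda_j\rho_j\beta(x_j)}.$$
By Lemma~\ref{blowup}(b), the leading coefficients of the equation subconverge to constants. The lower order terms are $O(\rho_j)$. We obtain, in $C^1_{loc}$, a nonconstant limit $v$ on $\R^2\backslash\{0\}$ that is harmonic after a linear change of variables, with $|\nabla v|\le C(|x|^{-4/5}+|x|^{-1/2})$. But a holomorphic function with this bound vanishes, a contradiction.

Otherwise $W/(\Lambda_j\bar h^{4/5})$ subconverges to a bounded nonzero solution of $\Delta v=2f''(0)v$ on $\S^2\backslash\{o_1,o_2\}$. The punctures are removable and $f''(0)>0$, so this is also impossible. This proves \eqref{tilt}, and Lemma~\ref{blowup}(d) gives the rest.
\end{proof}

We note one consequence. As $h_i\,d\theta=dz_i$, \eqref{tilt} gives
\begin{equation}\label{tail}
\int h_i^{3/4}\,d\theta\le C\int|z_i|^{-1/3}\,dz_i\longrightarrow0,
\end{equation}
where the integrals are taken over all points beyond a depth that tends to infinity.

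\section{Uniqueness for symmetric metrics}\label{s-unique}

Let $x_1,x_2,x_3$ be the coordinate functions of $\S^2$, and let $B$ be the band $\{|x_3|\le\frac14\}$. Fix a function $\chi_0(x_3)$ equal to $1$ above $B$ and to $0$ below $B$. For linear functions $\ell_1,\ell_2$ of $(x_1,x_2)$, put $\psi=\chi_0\ell_1+(1-\chi_0)\ell_2$, and define a horizontal vector field $Z$ by $d\psi=\det_{\bar g}(Z,\partial_z,\cdot)$. These fields form a space $\mathcal Z$. Each is divergence free, is a Killing field of $g_f$ outside $B$, and has $R_*Z=-Z$. Its values at the two poles can be prescribed freely.

Let $Z^\perp=g_0(Z,\nu)$ on the ends of $\Sigma_\infty$. By \eqref{tilt} and interior estimates for \eqref{mse},
\begin{equation}\label{zperp}
|Z^\perp|+\rho|\nabla Z^\perp|\le C(h/\rho)^{3/4},\qquad |LZ^\perp|\le Ch_i^{3/4}\,\mathbf 1_B\quad(i=1,2).
\end{equation}
In $B$ the first bound also holds with either pitch.

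We say that a function $v$ on $\Sigma_\infty$ is \emph{matched} if there is a single $Z\in\mathcal Z$ with $|v-Z^\perp|\le C\min(h_1,h_2)^{1/4}$ on both ends. We call $v$ \emph{even} if $v\circ R=v$. Let $N=g_0(\partial_z,\nu)$.

\begin{lemma}\label{matched}
A bounded Jacobi field $v$ on $\Sigma_\infty$ is matched in each of the following cases:
\begin{enumerate}
\item[(a)] $|v|\le C|N|$ on the ends.
\item[(b)] $v$ is even, and there is $Z\in\mathcal Z$ such that, for every $T$, $v-Z^\perp\to0$ on $\{|r|\le Th\}$ as the depth tends to infinity on either end.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on one end and orient each half so that $N>0$. Put $q=w_\theta$. Then $J=qN=-g_0(\partial_\theta,\nu)$ is a positive Jacobi field on the half. Since $\nabla\partial_z=f'\,\mathrm{Id}$, we have $LN=-2f''e^{-2f}N$. Consequently, for some $a>0$,
\begin{equation}\label{super}
LN\le0,\qquad L\sqrt{JN}\le\tfrac12\sqrt{JN}\Big(\frac{LJ}J+\frac{LN}N\Big)\le-a\sqrt{JN}.
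\end{equation}
Since $\sigma=\int_\theta^{\theta+2\pi}q$, the Harnack inequality, Lemma~\ref{blowup}(c) and \eqref{lip} give
\begin{equation}\label{q}
C^{-1}(\rho/h)^{-1/50}\le q/h\le C(\rho/h)^{1/50}.
\end{equation}
In particular, $\sqrt q\le C\min(h_1,h_2)^{1/4}$ by \eqref{tilt}.

We need the following maximum principle. Let $D$ be a half of the end, or its part $\{|r|\ge h\}$. If $Ly\ge0$ and $y\le CN$ on $D$, and $y\le0$ on $\partial D$, then $y\le0$. Indeed, $\varphi=\max(y/N,0)$ is a bounded subsolution of $\dv(N^2\nabla\varphi)=0$. So $\int\zeta^2N^2|\nabla\varphi|^2\le C\int|\nabla\zeta|^2$ for cutoff functions $\zeta(\theta)$. Since $\int d\phi/\rho\le C(1+|\theta|)$, logarithmic cutoffs make the right side arbitrarily small. Thus $\varphi$ is constant, and it vanishes at depth $0$.

In case (a), we apply this to $\pm v-CJ$ with $C$ large. We get $|v|\le Cq$, so $v$ is matched with $Z=0$.

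In case (b), let $v_0=v-Z^\perp$, which is even. For $\delta>0$ put $\Lambda=\sup|v_0|/(\sqrt q+\delta)$. It suffices to bound $\Lambda$ as $\delta\to0$, so suppose that $\Lambda\to\infty$. We claim that
\begin{equation}\label{core}
\sup_{|r|\le h}\frac{|v_0|}{\sqrt q+\delta}=o(\Lambda).
\end{equation}
If not, this fails near one axis, say the $i$-th, along a deep sequence $\theta_j$. Put $\lambda_j=\Lambda(\sqrt{h_i(\theta_j)}+\delta)$. In the blow-up we have $q/h\to1$, so $v_0/\lambda_j$ subconverges to a nonzero bounded even Jacobi field on the standard helicoid. By Lemma~\ref{liouville}, this is $\xi^\perp$ for a horizontal vector $\xi\ne0$.

Let $\mu$ be the conormal of the closed curve $X(\cdot,\theta)$ in the direction of increasing $\theta$, and put
$$\omega_\theta(v_1,v_2)=\int_{X(\cdot,\theta)}(v_1\partial_\mu v_2-v_2\partial_\mu v_1).$$
On the standard helicoid, the corresponding integral along a ruling is
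\begin{equation}\label{wronskian}
\omega_\theta(\xi^\perp,\xi_*^\perp)=2\det(\xi,\xi_*)
\end{equation}
for horizontal vectors $\xi,\xi_*$. Choose $Z_*\in\mathcal Z$ vanishing near the other pole, with $\det(\xi,Z_*(o_i))\ne0$. By \eqref{zperp}, \eqref{q} and interior estimates, the integrand of $\omega_{\theta_j}(v_0,Z_*^\perp)/\lambda_j$ is at most $C\rho^{-1}(\rho/h)^{1/100-3/4}$. By dominated convergence, this quotient has a nonzero limit.

On the other hand, the hypothesis and dominated convergence show that $\omega_\theta(v_0,Z_*^\perp)\to0$ as $|\theta|\to\infty$. We apply Green's formula beyond $\theta_j$, where only $B$ contributes. By \eqref{zperp}, \eqref{tilt} and \eqref{tail},
$$|\omega_{\theta_j}(v_0,Z_*^\perp)|\le C\Lambda\int h_i^{3/4}\big(h_i^{1/4}+\delta\big)\,d\theta\le C\Lambda\big(|z_i(\theta_j)|+o(1)\,\delta\big)=o(\lambda_j).$$
This contradiction proves \eqref{core}.

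On $\{|r|\ge h\}$ the function $N$ is bounded below, and on $B$ we have $h^{3/4}\le C\sqrt{JN}$ by \eqref{q}. By \eqref{zperp}, \eqref{super} and \eqref{core}, the maximum principle applies on $\{|r|\ge h\}$ to
$$y=\pm v_0-(C+o(\Lambda))\big(\sqrt{JN}+\delta N\big).$$
Since $\sqrt{JN}=N\sqrt q$, this gives $\Lambda\le C+o(\Lambda)$, which is absurd.
\end{proof}

Next we remove the matched Jacobi fields by changing the potential, in the spirit of \cite{cdm}. Fix an even function $b\ge0$ on $\Sigma_\infty$, with compact support outside $\{|z|\le2\}$, that is nonzero on both components.

\begin{lemma}\label{generic}
For all but countably many $t$, the equation $(L+tb)v=0$ has no nonzero matched solution.
\end{lemma}

\begin{proof}
Let $v_1,v_2$ be matched solutions for $t_1\ne t_2$, with vector fields $Z_1,Z_2$. On each hemisphere, $\int d\phi/\rho\le C\log(1/h)$. So by interior estimates, $\omega_\theta(v_1,v_2)-\omega_\theta(Z_1^\perp,Z_2^\perp)\to0$ on both ends. By \eqref{zperp} and \eqref{wronskian}, $\omega_\theta(Z_1^\perp,Z_2^\perp)$ has the same limit on both ends, determined by the values of $Z_1$ and $Z_2$ at the poles. The outward conormal of $K_k$ is $\mu$ on one end and $-\mu$ on the other. Green's formula on $K_k$, with $k\to\infty$, therefore gives $\int bv_1v_2=0$.

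By unique continuation, a nonzero solution is nonzero in $L^2(b\,dA)$. This space is separable, so it contains only countably many mutually orthogonal nonzero vectors.
\end{proof}

Using (C2) with a small $t$, we assume from now on that \emph{$\Sigma_\infty$ has no nonzero matched Jacobi field for $g_0$}. All the earlier statements apply to this metric.

\begin{proposition}\label{unique}
Let $\Sigma_j$ and $\Sigma_j'$ be approximating sequences with the same $g_j$, $k_j$ and $n_j\le\infty$. If the $g_j$ are symmetric, then $\Sigma_j=\Sigma_j'$ for large $j$.
\end{proposition}

\begin{proof}
We first show that $\Sigma_j$ is $R$-invariant. We omit the index $j$ where possible, and mark the data of $R\Sigma_j$ with a tilde. Thus $\tilde X(\phi,\theta)=RX(-\phi,\theta)$, so that $\tilde c_i=-c_i$, $\tilde z_i=z_i$, $\tilde w(\phi,\theta)=w(-\phi,\theta)$, and $\tilde y=-y\circ R$. Put
$$\epsilon=\epsilon_j=\sup|c_1|+\sup|c_2|+\sup|\tilde w-w|+\sup_{K_1}|\tilde y-y|.$$
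Then $\epsilon\to0$ by Lemma~\ref{decay}. Suppose that $\epsilon>0$ along a subsequence. At depth at least $1$,
\begin{equation}\label{e1}
|\tilde w_\phi-w_\phi|+|\tilde{\bar\nu}-\bar\nu|\le C\epsilon/\rho .
\end{equation}
This is trivial where $\rho\le C\epsilon$. Elsewhere it follows from (P2) and interior estimates for the difference of two minimal graphs.

\smallskip
\emph{Step 1: the estimate near the axes.} We claim that along any deep sequence, and for any fixed $T$,
\begin{equation}\label{e2}
|\tilde w-w|+h|\tilde w_\phi-w_\phi|+h|\tilde{\bar\nu}-\bar\nu|=o(\epsilon)\qquad\text{for }|r|\le T(h+\epsilon).
\end{equation}
If $h\le C\epsilon$, this follows from $d\to0$, from \eqref{normal}, and from $\tilde w=w$ on the axis. Suppose instead that $\epsilon/h\to0$, and rescale by $1/h$. Both surfaces converge to the same helicoid. Their difference, divided by $\epsilon/h$, subconverges to a bounded Jacobi field. By Lemma~\ref{liouville} and (P2), $(\tilde X-X)/\epsilon$ converges smoothly in the variables $(r/h,\theta)$ to a constant vector. This vector is horizontal because $\tilde z_i=z_i$, and \eqref{e2} follows.

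\smallskip
\emph{Step 2: the axes do not drift.} For $Z\in\mathcal Z$, consider the flux
$$F(\theta)=\int_{X(\cdot,\theta)}g_f(Z,\mu)=\int_{\S^1}e^{2f(w)}\det{}_{\bar g}(Z,\bar\nu,X_\phi)\,d\phi .$$
Since $R_*Z=-Z$, we have $\tilde F=-F$. Write $\bar\nu=\nu_3\partial_z+\nu_H$, and let $\varsigma$ be the sign of $\sin\phi$, which is also the sign of $\nu_3$. The integrand equals $\varsigma\,d\psi(P_\phi)+E$, where
$$E=\varsigma\big(e^{2f(w)}|\nu_3|-1\big)d\psi(P_\phi)+e^{2f(w)}w_\phi\det{}_{\bar g}(Z,\nu_H,\partial_z).$$
Hence
\begin{equation}\label{flux}
F=2\psi(c_2)-2\psi(c_1)+\int E\,d\phi .
\end{equation}
On each half, $E$ is a smooth function of $(P,P_\phi,w,w_\phi,\bar\nu)$ that vanishes to second order where $w$, $w_\phi$ and $\nu_H$ all vanish. By \eqref{tilt} and \eqref{e1}, $|\tilde E-E|\le C(h/\rho)^{3/4}\epsilon/\rho$. Its integral over $\{|r|\ge Th\}$ is at most $C\epsilon T^{-3/4}$. Along a deep sequence, its integral over $\{|r|\le Th\}$ is $o(\epsilon)$, by \eqref{e2}. Since $T$ is arbitrary and $2F=F-\tilde F$, we get
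\begin{equation}\label{flux2}
F(\theta_j)=2\ell_2(c_2(\theta_j))-2\ell_1(c_1(\theta_j))+o(\epsilon).
\end{equation}

By the first variation formula, $F(\theta')-F(\theta)$ is the integral of $-e^{2f}\bar g(\bar\nabla_{\bar\nu}Z,\bar\nu)$, with respect to $\bar g$-area, over the surface between the two curves. This integrand is supported in $B$, where $\tilde P=P$, and it is quadratic in $\nu_H$. Subtracting the same formula for $\tilde F$, and using \eqref{tilt} and \eqref{e1}, gives
$$|F(\theta')-F(\theta)|\le C\epsilon\int_\theta^{\theta'}\big(h_1^{3/4}+h_2^{3/4}\big).$$
By \eqref{tail}, this is $o(\epsilon)$ between any two deep sequences. If $n_j=\infty$, the two sequences may lie on different ends. The conclusion still holds, because by \eqref{flux} and the definition of admissibility $F$ has the same limit on both ends. As $\ell_1$ and $\ell_2$ are arbitrary, \eqref{flux2} gives $c_i(\theta_j)-c_i(\theta_j')=o(\epsilon)$. After passing to a subsequence, there are thus vectors $\xi_1,\xi_2$ such that
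\begin{equation}\label{drift}
(\tilde c_i-c_i)(\theta_j)/\epsilon\to\xi_i\qquad\text{for every deep sequence }\theta_j .
\end{equation}

\smallskip
\emph{Step 3: symmetry.} Both surfaces are $g_j$-minimal. So $(\tilde y-y)/\epsilon$ subconverges smoothly on compact sets to a bounded even Jacobi field $v$ on $\Sigma_\infty$. On the ends, $v$ is the normal component of $Y=\lim(\tilde X-X)/\epsilon$. By \eqref{e2}, \eqref{drift} and a diagonal argument, $Y\to\xi_i$ on the regions $\{|r|\le Th\}$ about the $i$-th axis, as the depth tends to infinity on either end. Lemma~\ref{matched}(b), with $Z(o_i)=\xi_i$, shows that $v$ is matched. Hence $v=0$.

By (P2), $Y=0$, and so $\xi_i=0$. Thus $\sup|c_i|$ and $\sup_{K_1}|\tilde y-y|$ are $o(\epsilon)$. Also $\tilde w-w=o(\epsilon)$ at bounded depth and, by \eqref{e2}, uniformly on $\{|r|\le h+\epsilon\}$. On $\{|r|\ge h+\epsilon\}$, the difference $\tilde W-W$ of the local graphs is defined at $P(\phi,\theta)$ and equals $\tilde w-w+o(\epsilon)$. By \eqref{mse}, it has no positive maximum or negative minimum in the interior, and it tends to $0$ at infinity if $n_j=\infty$. So $\sup|\tilde w-w|=o(\epsilon)$. We have shown that $\epsilon=o(\epsilon)$, a contradiction.

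\smallskip
\emph{Step 4: uniqueness.} We now know that, for large $j$, both $\Sigma_j$ and $\Sigma_j'$ have $c_i=0$, and that their height functions $w$ and $w'$ are even in $\phi$. On the axes, \eqref{theta} becomes
$$3w_\theta^2w_{\phi\phi}+w_{\theta\theta}=2f'(w)w_\theta^2 .$$
Together with \eqref{mse}, this shows that $w'-w$ has no positive maximum or negative minimum at positive depth, on or off the axes. So $\sup|w'-w|$ is attained at depth $0$.

Suppose that $\epsilon=\sup|w'-w|+\sup_{K_1}|y'-y|$ is positive along a subsequence. Then $(y'-y)/\epsilon$ subconverges to a Jacobi field $v$ with $|v|\le|N|$ on the ends. By Lemma~\ref{matched}(a), $v$ is matched, so $v=0$. By (P2), $w'-w=o(\epsilon)$ at depth $0$, hence everywhere. Again $\epsilon=o(\epsilon)$, a contradiction.
\end{proof}

\section{The sequence of closed minimal surfaces $\{\Sigma_n\}$}\label{s-sequence}

\begin{lemma}\label{isolating}
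There are $k$, $n_0$ and a neighborhood $\mathcal V$ of $g_0$ such that, for adapted $g\in\mathcal V$ and $n_0\le n<\infty$:
\begin{enumerate}
\item Every $(k,n)$-admissible surface has $d<\eta$, $|w|<1$ and $\|y\|_k<\delta_k$.
\item If $g$ is symmetric, there is at most one $(k,n)$-admissible surface.
\end{enumerate}
\end{lemma}

\begin{proof}
The ends of $\Sigma_\infty$ have $d\le\eta/2$ and $|w|<\frac12$. By Lemma~\ref{decay} and Proposition~\ref{unique}, there are $k$ and $\mathcal V$ such that the bounds on $d$ and $w$, and statement (2), hold for all $k\le n\le\infty$. Otherwise, counterexamples with $k\to\infty$ and $g\to g_0$ would form approximating sequences.

Fix this $k$. If the bound on $y$ failed for all choices of $n_0$ and of a smaller $\mathcal V$, there would be $(k,n_j)$-admissible surfaces with $\|y_j\|_k=\delta_k$, $g_j\to g_0$ and $n_j\to\infty$. By Lemma~\ref{compact}, they would subconverge to a $(k,\infty)$-admissible surface for $g_0$ with $\|y\|_k=\delta_k$. But $\Sigma_\infty$, for which $y=0$, is the only $(k,\infty)$-admissible surface for $g_0$.
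\end{proof}

Since $\Gamma$ is strictly stable, it persists under small changes of the metric. So for $g$ near $g_0$ there is a diffeomorphism $\Phi_g$ of $M$, depending continuously on $g$, such that $\Phi_g^*g$ is adapted. We take $\Phi_g$ to be the identity when $\Gamma$ is $g$-minimal. Let $\mathcal U$ be a convex open neighborhood of $g_0$ on which $\Phi_g^*g\in\mathcal V$. If $g_0$ has positive scalar curvature, we require the same of all metrics in $\mathcal U$.

\begin{proposition}\label{exist}
For infinitely many $n$, every $g\in\mathcal U$ has a $(k,n)$-admissible surface for $\Phi_g^*g$.
\end{proposition}

\begin{proof}
For large $m$, the surface $S_m$ of Proposition~\ref{model} is a small normal graph over $S^\pm$ in $\{1\le|z|\le2\}$. Cut off the graph function inside this region, and continue with $\Sigma_\infty$ beyond it. By (C1), the resulting closed surface is minimal for a symmetric metric $g_m$, and $g_m\to g_0$. It is $(k,n)$-admissible for an integer $n=n(m)\to\infty$. By the orthogonality argument of Lemma~\ref{generic}, now without boundary terms, $L+tb$ is invertible on it for all but countably many $t$. So by (C2) we may assume that it has no nonzero Jacobi field.

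Take $m$ so large that $g_m\in\mathcal U$ and $n\ge n_0$. Join $g_m$ to $g$ by a segment, and pull back each metric on it by its diffeomorphism $\Phi$. Let $\mathcal K$ be the set of $(k,n)$-admissible surfaces along this path. It is compact by Lemma~\ref{compact}, and it is open by Lemma~\ref{isolating}(1) and (P2). By Lemma~\ref{isolating}(2), it has exactly one surface over $g_m$. Theorem~\ref{degree} completes the proof.
\end{proof}

\section{The limit of the sequence $\Sigma_n$}\label{s-limit}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $g\in\mathcal U$. After applying $\Phi_g$, we may assume that $g$ is adapted. Let $\Sigma_n$ be the surfaces of Proposition~\ref{exist}, which are closed, connected, orientable, embedded and of genus $\gamma$. By Lemma~\ref{compact}, a subsequence converges at bounded depth to a $(k,\infty)$-admissible surface. Its two components $\Sigma^\pm$ are embedded and lie on opposite sides of $\Gamma$.

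By Lemma~\ref{ends}, the two halves of each end spiral into $\Gamma$. By admissibility, the $i$-th axes of both ends converge to the same point $p_i\in\Gamma$. This point is within distance $\eta$ of $o_i$, so $p_1\ne p_2$. This proves (2) and shows that $\overline{\Sigma^\pm}\backslash\Sigma^\pm=\Gamma$.

Along any deep sequence in $\Sigma_n$, the maximum principle gives $w\to0$. Then $h_i\to0$, and by \eqref{lip} the axis points converge to $p_i$. Hence $\rho$ is bounded below on the part of the spirals outside any neighborhood of $\{p_1,p_2\}$, and (P1) bounds the curvature there. In that region, the sheets at bounded depth converge smoothly to $\Sigma^\pm$, and the remaining sheets converge smoothly to $\Gamma$. This proves (1).

Lemma~\ref{blowup}(a), applied at deep points of the axes of $\Sigma_n$ and of $\Sigma^\pm$, gives (3). Each of the $n$ turns of $\Sigma_n$ covers the band $B$, so the area tends to infinity. Finally, the helicoid has infinite index, since it is periodic and unstable. By (3), the index of $\Sigma_n$ tends to infinity, which proves (4).
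\end{proof}

\begin{thebibliography}{99}

\bibitem{bh} {\bf C. B\"ar} and {\bf B. Hanke}, Boundary conditions for scalar curvature. Perspectives in Scalar Curvature, Vol. 2, World Scientific, 2023.

\bibitem{bb} {\bf L. B\'erard-Bergery}, Scalar curvature and isometry group. Spectra of Riemannian Manifolds, Kaigai, Tokyo, 1983, 9--28.

\bibitem{calle-lee} {\bf M. Calle} and {\bf D. Lee}, Non-proper helicoid-like limits of closed minimal surfaces in $3$-manifolds. arXiv:0803.0629.

\bibitem{carlotto} {\bf A. Carlotto}, Generic finiteness of minimal surfaces with bounded Morse index. arXiv:1509.07101.

\bibitem{ckm} {\bf O. Chodosh}, {\bf D. Ketover}, and {\bf D. Maximo}, Minimal hypersurfaces with bounded index. Invent. Math. {\bf 209} (2017), 617--664.

\bibitem{choi-schoen} {\bf H. Choi} and {\bf R. Schoen}, The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature. Invent. Math. {\bf 81} (1985), 387--394.

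\bibitem{cd} {\bf T. H. Colding} and {\bf C. De Lellis}, Singular limit laminations, Morse index, and positive scalar curvature. Topology {\bf 44} (2005), no. 1.

\bibitem{cdm} {\bf T. H. Colding}, {\bf C. De Lellis}, and {\bf W. P. Minicozzi}, Three circles theorems for Schr\"odinger operators on cylindrical ends and geometric applications. Comm. Pure Appl. Math. {\bf 61} (2008), 1540--1602.

\bibitem{cm-tori} {\bf T. H. Colding} and {\bf W. P. Minicozzi}, Examples of embedded minimal tori without area bounds. Int. Math. Res. Not. 1999, no. 20, 1097--1100.

\bibitem{cm-proper} {\bf T. H. Colding} and {\bf W. P. Minicozzi}, Embedded minimal disks: proper versus nonproper--global versus local. Trans. Amer. Math. Soc. {\bf 356} (2004), 283--289.

\bibitem{cm-multi} {\bf T. H. Colding} and {\bf W. P. Minicozzi}, The space of embedded minimal surfaces of fixed genus in a $3$-manifold. II. Multi-valued graphs in disks. Ann. of Math. (2) {\bf 160} (2004), 69--92.

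\bibitem{cm-cy} {\bf T. H. Colding} and {\bf W. P. Minicozzi}, The Calabi-Yau conjectures for embedded surfaces. Ann. of Math. (2) {\bf 167} (2008), 211--243.

\bibitem{dean} {\bf B. Dean}, Compact embedded minimal surfaces of positive genus without area bounds. arXiv:math/0308215.

\bibitem{gl} {\bf M. Gromov} and {\bf H. B. Lawson}, The classification of simply connected manifolds of positive scalar curvature. Ann. of Math. (2) {\bf 111} (1980), 423--434.

\bibitem{hnr} {\bf J. Hass}, {\bf P. Norbury}, and {\bf J. H. Rubinstein}, Minimal spheres of arbitrarily high Morse index. Comm. Anal. Geom. {\bf 11} (2003), 425--439.

\bibitem{hw-limits} {\bf D. Hoffman} and {\bf B. White}, Limiting behavior of sequences of properly embedded minimal disks. arXiv:1706.06186.

\bibitem{kramer} {\bf J. Kramer}, Examples of stable embedded minimal spheres without area bounds. arXiv:0812.3841.

\bibitem{lawson} {\bf H. B. Lawson}, Complete minimal surfaces in $S^3$. Ann. of Math. (2) {\bf 92} (1970), 335--374.

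\bibitem{mr} {\bf W. Meeks} and {\bf H. Rosenberg}, The uniqueness of the helicoid. Ann. of Math. (2) {\bf 161} (2005), 727--758.

\bibitem{qiu-yin} {\bf H. Qiu} and {\bf J. Yin}, A residual counterexample to the finite genus finite index conjecture on $\mathbb{RP}^3$. arXiv:2612.16193.

\bibitem{smale} {\bf S. Smale}, An infinite dimensional version of Sard's theorem. Amer. J. Math. {\bf 87} (1965), 861--866.

\bibitem{white-space} {\bf B. White}, The space of minimal submanifolds for varying Riemannian metrics. Indiana Univ. Math. J. {\bf 40} (1991), 161--200.

\bibitem{white-bumpy} {\bf B. White}, On the bumpy metrics theorem for minimal submanifolds. Amer. J. Math. {\bf 139} (2017), 1149--1155.

\end{thebibliography}
\end{document}
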